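\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{stan}[equation]{Dyadic assumption}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\BF}{\mathfrak{BF}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\cyc}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
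\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Leavitt path algebras and the Cartan determinant]{Classifying Leavitt path algebras up to isomorphism, and the Cartan determinant, in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over a field of characteristic zero, $\det(I-A_E)$ is a Morita invariant of the Leavitt path algebra of a finite purely infinite simple graph $E$. This completes the classification of these algebras and answers the algebraic Kirchberg--Phillips question in the negative. In particular, $L_2$ and its Cuntz splice $L_{2^-}$ are not isomorphic over $\C$. The main step is a proof of the Cartan determinant conjecture for split finite dimensional algebras in characteristic zero. It combines the torsion of Hochschild complexes with topological restriction homology and $K(1)$-local $K$-theory at the prime $2$.
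\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a finite directed graph, $A_E$ its incidence matrix and $L(E)$ its Leavitt path algebra over a field $k$ \cite{AAS}. Three invariants can be read off from $A_E$:
\[
\BF(E)=\operatorname{Coker}(I-A_E^t),\qquad [1]_E=\sum_{v\in E^0}[v]\in\BF(E),\qquad \det(I-A_E).
\]
The first two are $K_0(L(E))$ and the class of the unit, and the first determines the third up to sign. For purely infinite simple graphs, R\o rdam showed that the first two classify the graph $C^*$-algebra \cite{Ror}, while Abrams, Louly, Pardo and Smith showed that the three together determine $L(E)$ \cite{ALPS}. The \emph{algebraic Kirchberg--Phillips question} asks whether the sign can be dispensed with in the algebraic setting too; see \cite{CH,Ruiz}. We show that in characteristic zero it cannot.

\begin{thm}\label{intro:class}
Let $k$ be a field of characteristic zero and let $E$ and $F$ be finite, purely infinite simple graphs.
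\begin{itemize}
\item[i)] The rings $L(E)$ and $L(F)$ are Morita equivalent if and only if $\BF(E)\cong\BF(F)$ and $\det(I-A_E)=\det(I-A_F)$.
\item[ii)] They are isomorphic if and only if $(\BF(E),[1]_E)\cong(\BF(F),[1]_F)$ and $\det(I-A_E)=\det(I-A_F)$.
\end{itemize}
\end{thm}

The standard test case for the question consists of the algebra $L_2$ of the graph with one vertex and two loops and the algebra $L_{2^-}$ of its Cuntz splice. Both have trivial $K_0$, and their determinants are $-1$ and $1$. By Theorem \ref{intro:class} they are not even Morita equivalent.

Earlier results either weaken the notion of equivalence or impose additional structure. Corti\~nas and Montero proved that the sign is irrelevant up to polynomial homotopy \cite{CM}. Corti\~nas obtained an involution preserving version of this \cite{C}, which was the starting point of the present article. In the other direction, Johansen and S\o rensen distinguished $L_2$ from $L_{2^-}$ as $*$-algebras over $\Z$ \cite{JS}, and \cite{C} distinguishes them as $\Z/2\Z$-graded algebras. Recently Bilich and Dor-On identified graded Morita equivalence with strong shift equivalence \cite{BD}. In Theorem \ref{intro:class}, no involution, grading or diagonal subalgebra is assumed to be preserved.

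We deduce Theorem \ref{intro:class} from the following, which is our main result.

\begin{thm}\label{intro:cartan}
Let $\Lambda$ be a split finite dimensional algebra over a field of characteristic zero. If $\Lambda$ has finite global dimension, then $\det C_\Lambda=1$.
\end{thm}

Here $C_\Lambda$ is the \emph{Cartan matrix}, which records the multiplicities of the simple modules in the indecomposable projective ones. An algebra is \emph{split} if its quotient by the radical is a product of matrix algebras over the ground field, as is always the case when that field is algebraically closed. Eilenberg observed in 1954 that finite global dimension forces $\det C_\Lambda=\pm1$ \cite{Eil}. The \emph{Cartan determinant conjecture} asserts that the sign is positive. It has been proved, among other cases, in global dimension two \cite{Zac}, for positively graded algebras \cite{Wil}, for quasi-hereditary algebras \cite{BuF} and for representation-finite algebras \cite{Eno,CG}; see \cite{LSZ} for a recent account. Our results do not cover non-split algebras or fields of positive characteristic.

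The idea of the proof of Theorem \ref{intro:cartan} is this. Let $M$ be a finite projective bimodule resolution of $\Lambda$. Its $N$-th cyclic tensor power carries an action of the cyclic group $C_N$ and two differentials with the same homology, namely the Hochschild differential and a one-sided one. The quotient of their torsions is a unit $w_N$ of $k[C_N]$. A duality argument shows that when $N$ is a power of $2$, $w_N$ is $1$ on all nontrivial characters. Its value on the trivial character has the form $u(\Lambda)y^N$, and
\begin{equation}\label{intro:u}
u(\Lambda^{\op})=u(\Lambda)\det C_\Lambda .
\end{equation}
We may assume that $k$ is a finite extension of $\Q_2$. We show that after passing to the topological restriction homology $TR$ of the ring of integers, $w_N$ tends to $w_0=1$ as $N$ tends to $0$ in the $2$-adic topology. Thus $u(\Lambda)$ and $u(\Lambda^{\op})$ become trivial in $TR$, whereas $-1$ does not. The reduction of $\Lambda$ modulo $2$ may have infinite global dimension; $K(1)$-localization removes the errors that this causes.

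Several ingredients come from earlier work. Igusa related the Cartan determinant of a graded algebra to cyclic homology \cite{Igu}. Cyclic tensor powers of bimodules are the basis of the work of Lindenstrauss and McCarthy \cite{LM}, and the use of two differentials to describe $K$-theory classes is due to Grayson \cite{Gra}. Our duality is a chain level form of the Mukai pairing \cite{Shk}. The continuity statement was suggested by the modular invariance of iterated traces \cite{TV,BZN}, although that theory is not used. The deepest results we quote are those of Bhatt, Clausen and Mathew \cite{BCM} and of McCandless \cite{McC}.

The article is organized in the following way. Section \ref{sec:prelis} fixes notation and recalls known results. Section \ref{sec:cyc} studies determinants of cyclic tensor powers over a semisimple algebra; the Cartan determinant enters through Proposition \ref{prop:rotate}. In Section \ref{sec:torsion} we define $w_N$ and $u(\Lambda)$ and prove \eqref{intro:u} (Theorem \ref{thm:u}). Section \ref{sec:period} contains Theorem \ref{thm:period}, from which the continuity statement is derived. In Section \ref{sec:detect} we check that $TR$ detects $-1$. These results are assembled in Section \ref{sec:cartan}, where Theorem \ref{intro:cartan} is proved. Section \ref{sec:morita}, which is independent of Sections \ref{sec:cyc}--\ref{sec:cartan}, attaches two algebras of finite global dimension to an isomorphism of Leavitt path algebras (Theorem \ref{thm:reduce}). Theorem \ref{intro:class} is proved in Section \ref{sec:class}.

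\section{Preliminaries}\label{sec:prelis}

\subsection{Bimodules and cyclic tensor powers}

Complexes are graded homologically, and the Koszul sign rule is in force. For bimodules over an algebra $\Lambda$, juxtaposition denotes the tensor product over $\Lambda$, and $M^0=\Lambda$. Put $\cyc{M}=M/[\Lambda,M]$. There is a \emph{rotation} isomorphism $\cyc{MM'}\cong\cyc{M'M}$. In particular the generator $g$ of $C_N$ acts on $\cyc{M^N}$ by moving the first factor to the end.

If $M$ is a bounded complex of finitely generated projective bimodules, we write $M^\vee=\Hom_\Lambda(M,\Lambda)$ for its dual as a right module. It comes with chain maps of bimodules
\[
\ev:M^\vee M\to\Lambda,\qquad \coev:\Lambda\to MM^\vee .
\]

Let $S=k^n$, with primitive idempotents $e_1,\dots,e_n$. All $S$-bimodules will be graded and finite dimensional. Tensor products over $S$ are denoted by a dot, and $W^{(N)}$ is the $N$-th cyclic tensor power of $W$ over $S$. We write $\dim W$ for the integer matrix whose $(i,j)$ entry is the Euler characteristic of $e_iWe_j$. If $\dim W=\dim W'$, there are contractible complexes of $S$-bimodules $Z$ and $Z'$ with $W\oplus Z\cong W'\oplus Z'$ as graded bimodules.

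\subsection{Determinants}\label{subsec:det}

A finite dimensional graded vector space $X$ has a determinant line $\det X$ \cite{KM}, on which an automorphism $\alpha$ acts by its superdeterminant $\sdet\alpha$. A differential $d$ on $X$ gives an isomorphism $\det X\cong\det H(X,d)$, which is natural for isomorphisms of complexes and compatible with short exact sequences. We shall use the following standard consequence.
\begin{itemize}
\item[(D)] Let $(X,d',d'')$ be a finite dimensional double complex such that $H(X,d')$ is concentrated in $d'$-degree zero. Then the isomorphism attached to $d'+d''$ is the composite
\[
\det X\cong\det H(X,d')\cong\det H(H(X,d'),d'').
\]
\end{itemize}

Assume that $k$ has characteristic zero and that $C_N$ acts on $X$. For $\zeta\in\mu_N(\bar k)$ let $X_\zeta\subset X\otimes\bar k$ be the $\zeta$-eigenspace of $g$. A \emph{marking} of an equivariant differential $d$ is an equivariant isomorphism $H(X,d)\cong S$, where $S$ has degree zero and trivial action. Together with $e_1\wedge\dots\wedge e_n$, it determines a generator of each $\det X_\zeta$. Write $\omega(d)$ for this family of generators. The quotient of two such families is a Galois equivariant function $\mu_N(\bar k)\to\bar k^\times$, that is, a unit of $k[C_N]$.

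If $\alpha:(X,d')\to(X,d)$ is an equivariant isomorphism respecting the markings, then $\omega(d)/\omega(d')$ has value $\sdet(\alpha|X_\zeta)$ at $\zeta$. In particular, for $\zeta\neq1$, this value is inverted when both differentials are replaced by their transposes on $(X_\zeta)^*$.

\subsection{\texorpdfstring{$K(1)$}{K(1)}-localization}

We work at the prime $2$. For $\nu\ge2$, the homotopy groups $\pi_*(X;\Z/2^\nu)$ of a spectrum are killed by $2^\nu$. They carry a natural operator $v$ of some degree $q>0$, induced by an Adams self-map of the Moore spectrum, and \cite[Section 4]{Bou}
\[
v^{-1}\pi_*(X;\Z/2^\nu)=\pi_*(L_{K(1)}X;\Z/2^\nu).
\]
For a dg category $\cZ$ over $\Z$, let $\cZ[1/2]$ be obtained by inverting $2$ in all morphism complexes.

\begin{thm}[{\cite[Theorem 1.1]{BCM}}]\label{thm:bcm}
The map $K(\cZ)\to K(\cZ[1/2])$ induces an isomorphism on $v^{-1}\pi_*(-;\Z/2^\nu)$.
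\end{thm}

The theorem is stated in \cite{BCM} for dg rings. The version above follows from Morita invariance and passage to filtered colimits.

\subsection{Topological restriction homology}\label{subsec:tr}

We use topological Hochschild homology of small dg categories, with its cyclotomic structure \cite{HM1,BM}. It is Morita invariant and has external products. Put
\[
T^m(\cC)=THH(\cC)^{C_{2^m}}\quad(m\ge0),\qquad TR(\cC)=\operatorname{holim}_m T^m(\cC),
\]
the limit being taken along the restriction maps. An additional grading on the morphisms of $\cC$ splits the cyclic bar construction, so that $THH(\cC)=\bigoplus_dTHH(\cC)(d)$. The restriction map halves $d$, and the fundamental cofibre sequence has the summand
\begin{equation}\label{seq:norm}
THH(\cC)(2^m)_{hC_{2^m}}\to THH(\cC)(2^m)^{C_{2^m}}\to THH(\cC)(2^{m-1})^{C_{2^{m-1}}}.
\end{equation}

Two additional gradings will occur, which we call \emph{internal degree} and \emph{weight}. \emph{When $\cC$ has an internal grading, $T^m(\cC)$ denotes the summand of internal degree zero.} For an internally graded commutative ring $R$, let $\Perf^{\gr}(R)$ be the dg category of perfect complexes of graded modules, with morphisms of all internal degrees. By Morita invariance, $T^m(\Perf^{\gr}R)\simeq T^m(R)$.

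Let $\cZ$ be a dg category concentrated in internal degree zero, and $\cZ\otimes\cC\to\Perf^{\gr}(R)$ a graded functor. The cyclotomic trace $K(\cZ)\to T^m(\cZ)$ and the external product give a pairing $K(\cZ)\wedge T^m(\cC)\to T^m(R)$, natural in all the data. Thus each $\theta\in\pi_0T^m(\cC)$ defines a map
\[
\tr_\theta:K(\cZ)\to T^m(R),
\]
which depends additively on $\theta$.

For example, let $\End^{\gr}(R)$ be the category of graded dg $R[x]$-modules that are perfect over $R$, where $x$ has degree zero. Take $\cC=\Z[x]$, and let $[x]\in\pi_0T^m(\Z[x])$ be the Teichm\"uller class \cite{HM1}. It is represented by the fixed point $x\wedge\dots\wedge x$, so it has weight $2^m$ if $x$ has weight $1$. We obtain
\[
\tr=\tr_{[x]}:K(\End^{\gr}R)\to T^m(R).
\]
The same applies to the ungraded category $\End(R)$ of an ungraded ring. Let $\iota_0,\iota_1:K(R)\to K(\End R)$ equip a complex with the zero and with the identity endomorphism. Since $[0]=0$ and $[1]=1$, we have $\tr\iota_0=0$, and $\tr\iota_1$ is the cyclotomic trace.

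\subsection{Path algebras and Leavitt path algebras}

We follow the conventions of \cite{AAS}. Thus $e^*f=\delta_{e,f}r(e)$ for edges $e$ and $f$, and a vertex which is not a sink is the sum of the $ee^*$ over the edges it emits. A finite graph is \emph{purely infinite simple} if $L(E)$ is; this does not depend on $k$. Such a graph has no sinks, and each of its vertices connects to a cycle with an exit.

Let $E$ be a finite graph without sinks, $L=L(E)$, $R\subset L$ the path algebra and $J\subset R$ the ideal generated by the edges. The ring $R$ is left and right hereditary. Call a right ideal of $R$ \emph{open} if it contains a power of $J$.

\begin{lem}\label{lem:path}
Every finitely generated left $R$-submodule of $L$ is projective. A right ideal $X\subset R$ is open if and only if $XL=L$. In that case $X$ is finitely generated projective, and multiplication $X\otimes_RU\to L$ is injective for every left $R$-submodule $U\subset L$.
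\end{lem}
\begin{proof}
We have $1=\sum_{|\alpha|=m}\alpha\alpha^*$, and every $a\in L$ satisfies $aJ^m\subset R$ for large $m$. So $a\mapsto(a\alpha)_{|\alpha|=m}$ embeds a given finitely generated left submodule in a free module. This proves the first assertion, and shows that $L$ is left flat. The same two facts give $J^mL=L$, and show that $1\in XL$ implies $J^m\subset X$ for some $m$. An open right ideal is finitely generated because $J^m$ is and $R/J^m$ is finite dimensional. Finally, $X\otimes_RU\to X\otimes_RL\to L$ is injective by flatness of $X$ and of $L$.
\end{proof}

\section{Determinants of cyclic tensor powers}\label{sec:cyc}

In this section and the next, $k$ has characteristic zero and $S=k^n$ with $n\ge3$. For $a\in k^\times$ let $\delta_N(a)\in k[C_N]^\times$ have value $a$ at $\zeta=1$ and value $1$ elsewhere. Put
\[
\cG=\Big(\prod_{N\ge1}k[C_N]^\times\Big)\Big/\big\{(\delta_N(y^N))_N:y\in k^\times\big\}.
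\]
The values at $\zeta\ne1$ of an element of $\cG$ are well defined. We call two sequences of generators \emph{equivalent} if their quotient is trivial in $\cG$.

\begin{lem}\label{lem:ambig}
Let $W$ be an $S$-bimodule with $\dim W=I$ and $\alpha$ a graded automorphism of $W$. Put $y=\sdet(\alpha|W^{(1)})$. Then the superdeterminant of $\alpha^{\otimes N}$ on $W^{(N)}_\zeta$ is $y^N$ if $\zeta=1$, and is $1$ otherwise.
\end{lem}
\begin{proof}
We are comparing two characters of a product of general linear groups, so it is enough to compare their derivatives at the identity. For an endomorphism $\beta$ of $W$, let $\Str\beta$ be the matrix of its supertraces on the spaces $e_iWe_j$. If $c=\gcd(l,N)$, then
\[
\str(g^l\alpha^{\otimes N}|W^{(N)})=\operatorname{trace}\big((\Str\alpha^{N/c})^c\big).
\]
Since $\Str(\id)=I$, the derivative of the right hand side in the direction $\beta$ is $N\operatorname{trace}(\Str\beta)$. This does not depend on $l$, so only $\zeta=1$ contributes to it. It is also the derivative of $y^N$.
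\end{proof}

Let $\dim W=I$. Choose a contractible complex $(Z,d_Z)$, a bimodule differential $\partial$ on $W\oplus Z$, and a bimodule isomorphism $H(W\oplus Z,\partial)\cong S$. Then $\partial$ induces a marked differential on each $(W\oplus Z)^{(N)}$. The homology of the same space with respect to $d_Z$ is $W^{(N)}$. Use the resulting isomorphism of determinants to transport $\omega(\partial)$ to $W^{(N)}$. As $N$ varies we obtain a sequence of generators, which we call $\omega(W)$.

\begin{lem}\label{lem:omega}
Up to equivalence, $\omega(W)$ is independent of all choices. If $d$ is a bimodule differential on $W$, then the isomorphisms of determinants given by $d$ carry $\omega(W)$ to $\omega(H(W,d))$.
\end{lem}
\begin{proof}
For fixed $Z$, two choices of $\partial$ have the same ranks. They are therefore conjugate by an automorphism compatible with the identifications of their homology with $S$, and Lemma \ref{lem:ambig} applies. Next let $Z'$ be contractible and replace $(Z,\partial)$ by $(Z\oplus Z',\partial\oplus d_{Z'})$. By (D), applied to $(d_{Z'},\partial)$ and to $(d_{Z'},d_Z)$, this does not change $\omega(W)$. The first assertion follows. For the second, write $(W,d)=H(W,d)\oplus Z'$ with $Z'$ contractible, choose $Z$ and $\partial$ for $H(W,d)$, and use $Z$ and $\partial\oplus d_{Z'}$ for $W$. Then apply (D) in the same way.
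\end{proof}

\begin{prop}\label{prop:rotate}
Let $U$ and $V$ be $S$-bimodules with $\dim U\dim V=I$. Identify $(U\cdot V)^{(N)}$ with $(V\cdot U)^{(N)}$ by rotation. Then
\[
\omega(U\cdot V)/\omega(V\cdot U)=(\delta_N(\det\dim U))_N\quad\text{in }\cG.
\]
\end{prop}
\begin{proof}
Call the left hand side $\rho(U,V)$. By Lemma \ref{lem:omega}, it is unchanged if we add contractible complexes to $U$ and $V$. So it depends only on $\dim U$, and defines a function $\rho:\operatorname{GL}_n(\Z)\to\cG$. Rotating $U\cdot U'$ in two steps, we get
\[
\rho(U\cdot U',V'\cdot V)=\rho(U,U'\cdot V'\cdot V)\,\rho(U',V'\cdot V\cdot U).
\]
Thus $\rho$ is a homomorphism. As $n\ge3$, it factors through the determinant.

Now let $U=V$ be concentrated in degree zero, with $\dim U$ the matrix of a transposition $\sigma$. Then $(U\cdot V)^{(N)}$ has dimension $n$ and trivial $C_N$-action. Rotation sends its $i$-th basis vector to the $\sigma(i)$-th basis vector of $(V\cdot U)^{(N)}$. Hence $\rho(\sigma)=(\delta_N(-1))_N$.
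\end{proof}

\section{Torsion of an algebra of finite global dimension}\label{sec:torsion}

Let $\Lambda=S\oplus\rad\Lambda$ be a finite dimensional algebra of finite global dimension, and $\pi:\Lambda\to S$ the projection. Up to transposition, $C_\Lambda=\dim\Lambda$. A \emph{model} of $\Lambda$ is a bounded complex $(M,d)$ of finitely generated projective bimodules with a quasi-isomorphism $\varepsilon:M\to\Lambda$. Models exist because $S$ is separable; for the same reason every finite dimensional bimodule has a finite projective resolution.

Write $M=\Lambda\cdot V\cdot\Lambda$ as a graded bimodule. Then
\[
\cyc{M^N}=(\Lambda\cdot V)^{(N)}\cong(V\cdot\Lambda)^{(N)}.
\]
This space has two marked differentials. First, $M^N$ is again a model, so $(\cyc{M^N},d)$ computes $HH_*(\Lambda)$. Since $HH_*(\Lambda)=HH_*(S)=S$ \cite[Section 2.5]{Kel}, the equivariant map $\cyc{M^N}\to S$ induced by $\pi\varepsilon$ is a marking. Second, the complex $MS=\Lambda\cdot V$ has a differential $\partial$ with homology $S$. In particular $\dim(\Lambda\cdot V)=I$. The differential that $\partial$ induces on $(\Lambda\cdot V)^{(N)}$ is marked by the same map. Put
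\begin{equation}\label{eq:wN}
w_N=\omega(d)/\omega(\partial)\in k[C_N]^\times .
\end{equation}
The class of $(w_N)_N$ in $\cG$ is $w(\Lambda)=\omega(d)/\omega(\Lambda\cdot V)$. By Proposition \ref{prop:rotate},
\begin{equation}\label{eq:wprime}
\omega(d)/\omega(V\cdot\Lambda)=w(\Lambda)\cdot(\delta_N(\det C_\Lambda))_N .
\end{equation}

\begin{lem}\label{lem:model}
The class $w(\Lambda)$ does not depend on the model or on the choice of $V$.
\end{lem}
\begin{proof}
Two choices of $V$ are related by a graded automorphism of $M$ which is the identity on $SMS$. Such an automorphism is unipotent, and so it acts trivially on all the determinant lines involved.

Any two models are homotopy equivalent over $\Lambda$. They therefore become isomorphic, compatibly with the markings, after adding complexes $\Lambda\cdot Z\cdot\Lambda$ with $Z$ contractible. Let $M'=M\oplus\Lambda\cdot Z\cdot\Lambda$. The homology of $\cyc{M'^N}$ with respect to $d_Z$ is $\cyc{M^N}$. The resulting isomorphism of determinants preserves the numerator of $w(\Lambda)$ by (D), and the denominator by Lemma \ref{lem:omega}.
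\end{proof}

\begin{prop}\label{prop:dual}
If $\zeta\ne1$, then $w_N(\zeta)^2=1$.
\end{prop}
\begin{proof}
Write $*$ for the $k$-linear dual. The bimodule dual of $M$ is $M^!=\Lambda\cdot V^*\cdot\Lambda$, and
\[
M^\vee\cong M^!\Lambda^*=\Lambda\cdot V^*\cdot\Lambda^*.
\]
Thus $\cyc{(M^\vee)^N}=(V^*\cdot\Lambda^*)^{(N)}$. On this space let $d^\vee$ be the differential induced by that of $M^\vee$. Let $\partial^*$ be the one induced by the transpose of $\partial$ on $V^*\cdot\Lambda^*=(\Lambda\cdot V)^*$. We compute the value $c$ of $\omega(d^\vee)/\omega(\partial^*)$ at $\zeta$ in two ways. No markings are needed, since both differentials turn out to be acyclic on the $\zeta$-eigenspace.

Let $Q\to\Lambda^*$ be a finite projective bimodule resolution. As $\varepsilon$ is a homotopy equivalence of right modules, $M^\vee$ is quasi-isomorphic to $\Lambda$. So $M'=M^!Q$ is a model. We may write $M'=\Lambda\cdot V'\cdot\Lambda$ with $V'\cdot\Lambda=V^*\cdot Q$. Then $\cyc{M'^N}=(V^*\cdot Q)^{(N)}$ is a double complex, and its homology for the differential coming from $Q$ is $\cyc{(M^\vee)^N}$. By (D) and Lemma \ref{lem:omega}, $c$ is the value at $\zeta$ of the left hand side of \eqref{eq:wprime} for the model $M'$. Hence $c=w_N(\zeta)$, by Lemma \ref{lem:model}.

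On the other hand, for $\phi_i\in M^\vee$ and $p_i\in M$, let $\Phi_i$ be the $k$-linear endomorphism $a\mapsto\phi_i(ap_i)$ of $\Lambda$. The formula
\[
(\phi_N\otimes\dots\otimes\phi_1,\ p_1\otimes\dots\otimes p_N)=\operatorname{trace}(\Phi_N\circ\dots\circ\Phi_1)
\]
defines a pairing of $\cyc{(M^\vee)^N}$ with $\cyc{M^N}$ for which $d^\vee$ is the transpose of $d$. Evaluating on elements $\phi_i\in V^*\cdot\Lambda^*$ and $p_i\in\Lambda\cdot V$, we see that it is the product of the evaluation pairings of the $N$ factors. So it is perfect, and $\partial^*$ is the transpose of $\partial$.

The pairing is invariant under a cyclic permutation of the indices. The two arguments list their factors in opposite orders, so this says that $(g^{-1}\phi,gp)=(\phi,p)$. Therefore the $\zeta$-eigenspace is paired with the $\zeta$-eigenspace, for the same $\zeta$. By Subsection \ref{subsec:det}, $c=w_N(\zeta)^{-1}$.
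\end{proof}

\begin{thm}\label{thm:u}
Let $k$ be a finite extension of $\Q_2$ and $N$ a power of $2$. Then $w_N(\zeta)=1$ for all $\zeta\ne1$. The element
\[
u(\Lambda)=w_N(1)^2/w_{2N}(1)\in k^\times
\]
is independent of $N$ and of the model, and $u(\Lambda^{\op})=u(\Lambda)\det C_\Lambda$.
\end{thm}
\begin{proof}
Compute $w(\Lambda)$ using the model $M^2$ and the differential that $\partial$ induces on $(\Lambda\cdot V)\cdot(\Lambda\cdot V)$. The $N$-th complex we obtain is $\cyc{M^{2N}}$, with the action of $g^2$. By Lemma \ref{lem:model} there is $y\in k^\times$ such that, for all $N$ and all $\xi\in\mu_{2N}\setminus\{\pm1\}$,
\begin{equation}\label{eq:dist}
w_{2N}(\xi)w_{2N}(-\xi)=w_N(\xi^2),\qquad w_{2N}(1)w_{2N}(-1)=w_N(1)y^N .
\end{equation}

Let $N$ be a power of $2$ and $1\ne\zeta\in\mu_N$. By \eqref{eq:dist}, $w_N(\zeta)$ is the product of the $w_{2^jN}(\xi)$ over all $\xi$ with $\xi^{2^j}=\zeta$. Each such $\xi$ has order at least $2^{j+1}$. The Galois group of $k(\mu_{2^\infty})/k$ is open in $\Z_2^\times$, so for large $j$, $\xi$ and $-\xi$ are conjugate over $k$. By Proposition \ref{prop:dual} their factors are equal signs. Hence $w_N(\zeta)=1$.

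The second identity of \eqref{eq:dist} now gives $w_N(1)=w_1(1)y^{N-1}$. So $u(\Lambda)=w_1(1)/y$ for every $N$. It depends only on the class $w(\Lambda)\in\cG$.

Finally, $M$ is also a model of $\Lambda^{\op}$. Reversing the order of the factors identifies the cyclic tensor powers for the two algebras, together with $d$ and its marking. It replaces $g$ by $g^{-1}$ and $\Lambda\cdot V$ by $V\cdot\Lambda$. The last assertion thus follows from \eqref{eq:wprime}.
\end{proof}

\section{A periodicity theorem}\label{sec:period}

In this section $\cR$ is an internally graded commutative ring and $B$ is a graded $\cR$-algebra which is finitely generated and free as a module. Bimodules are graded and $\cR$-central; they are the modules over $B^e=B\otimes_\cR B^{\op}$. Fix a bounded complex $\bM$ of finitely generated projective bimodules, and put $\Psi Q=\bM Q\bM^\vee$.

Let $\cT$ be the following dg category. Its objects are the bounded complexes of finitely generated projective bimodules, and
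\[
\cT(P,Q)=\bigoplus_{d\ge0}\cT_d(P,Q),\qquad \cT_d(P,Q)=\Hom_{B^e}(P,\Psi^dQ).
\]
The composite of $f\in\cT_d(P,Q)$ and $f'\in\cT(Q,Q')$ is $\Psi^d(f')\circ f$. Morphisms of all internal degrees are allowed, and those in $\cT_d$ have weight $d$. Since $\Psi(\bM Q)=\bM\Psi(Q)$, there is an $\cR$-linear functor which preserves both gradings,
\[
\Theta:\cT\to\cT,\qquad \Theta P=\bM P,\quad \Theta f=\id_\bM\otimes f .
\]

The functor $\Psi$ is exact, because $\bM$ is right projective and $\bM^\vee$ is left projective. It is given by tensoring with the complex of $B^e$-bimodules $\Psi(B^e)$. Restricting to the generator $B^e$, we see that $\cT$ is Morita equivalent to the tensor algebra of $\Psi(B^e)$ over $B^e$, and that composition gives quasi-isomorphisms
\begin{equation}\label{eq:tensor}
\cT_a\otimes^L_{\cT_0}\cT_b\overset{\sim}{\longrightarrow}\cT_{a+b}.
\end{equation}
In particular, each weight summand $THH(\cT)(d)$ is bounded below.

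The next lemma is well known; the homotopy is Connes' operator, as in \cite{GJ}.

\begin{lem}\label{lem:twist}
A dg endofunctor $G$ of an $\cR$-linear dg category $\cC$ acts on the Hochschild complex of $\cC$ with coefficients in $\cC(-,G-)$ by a map which is $\cR$-linearly homotopic to the identity.
\end{lem}
\begin{proof}
The $n$-chains are spanned by strings $P_0\to\dots\to P_n\to GP_0$, and the $i$-th face omits $P_i$. Extend such a string to the right by putting $P_{i+n+1}=GP_i$. Let $h_j$ send it to the $(n+1)$-chain
\[
P_j\to\dots\to P_{j+n+1}\overset{\id}{\longrightarrow}GP_j ,
\]
and put $h=\sum_{j=0}^n(-1)^{n(j+1)}h_j$. Write $b$ for the Hochschild boundary. In $bh+hb$ the inner faces of the $h_j$ cancel against $hb$, and the outer faces telescope to $G-\id$.
\end{proof}

\begin{thm}\label{thm:period}
Let $\theta\in\pi_0T^m(\cT)$ have weight $2^m$, and let $\nu\ge1$. If $N$ is a sufficiently large power of $2$, then $\Theta^N\theta-\theta\in2^\nu\pi_0T^m(\cT)$.
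\end{thm}
\begin{proof}
Let $d\ge1$. Hochschild homology will be taken relative to $\cR$; all our morphism complexes are bounded complexes of projective $\cR$-modules in each weight.

\emph{Step 1: $\Theta^d$ is the identity of $HH(\cT_0;\cT_d)$ in the derived category of $\cR$.} Let $\cC_l$ and $\cC_r$ be the dg categories of bounded complexes of finitely generated projective left and right $B$-modules. The functor $\otimes_\cR:\cC_l\otimes_\cR\cC_r\to\cT_0$ is a Morita equivalence. Under it, $\cT_d$ restricts to
\[
\Hom(-,\bM^d-)\otimes_\cR\Hom(-,-(\bM^\vee)^d),
\]
and $\Theta$ acts on the first factor only. Now use the K\"unneth formula and Lemma \ref{lem:twist}, with $G=\bM^d\otimes_B-$.

\emph{Step 2: for every $\cR$-module $Y$, $\Theta^d-1$ is nilpotent on the homology of $HH(\cT)(d)\otimes^L_\cR Y$.} Filter the Hochschild complex by the number of letters of positive weight. Refine the filtration according to whether the zeroth letter has positive weight. This filtration is finite and $\Theta$-stable. Each quotient is a sum of shifts of cyclic derived tensor products, over $\cT_0$, of bimodules $\cT_{d_i}$ with $\sum d_i=d$. By \eqref{eq:tensor}, each of these is $\Theta$-equivariantly quasi-isomorphic to $HH(\cT_0;\cT_d)$. Apply Step 1.

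\emph{Step 3: $\Theta^d-1$ is nilpotent on each homotopy group of $THH(\cT)(d)$.} This spectrum is a module over $THH(\cR)$, the map $\Theta$ is linear, and
\[
THH(\cT)(d)\wedge_{THH(\cR)}\cR\simeq HH(\cT)(d).
\]
The Postnikov tower of $THH(\cR)$ therefore gives a $\Theta$-equivariant filtration with quotients $HH(\cT)(d)\otimes_\cR^LTHH_j(\cR)[j]$. As $THH(\cT)(d)$ is bounded below, only finitely many of them contribute to a given homotopy group. Apply Step 2.

\emph{Step 4.} Put $\sigma=\Theta^{2^m}$, and let $d$ divide $2^m$. By Step 3 and the homotopy orbit spectral sequence, $\sigma-1$ is nilpotent on each homotopy group of $THH(\cT)(d)_{hC_d}$. By \eqref{seq:norm} and induction, $(\sigma-1)^c\theta=0$ for some $c$. Hence
\[
\sigma^{2^b}\theta-\theta=\sum_{0<i<c}\binom{2^b}{i}(\sigma-1)^i\theta .
\]
For large $b$, all these binomial coefficients are divisible by $2^\nu$.
\end{proof}

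Next we describe the class $\theta$ to which the theorem will be applied, and the objects with which it will be paired.

For a graded commutative $\cR$-algebra $R$, let $\cZ(R)$ be the derived category of those graded dg modules over $R\otimes_\cR\cT$ whose values are perfect over $R$. We regard it as a dg category, with morphisms of internal degree zero. By the tensor algebra description of $\cT$, an object amounts to a complex $Z$ of $R\otimes_\cR B$-bimodules, perfect over $R$, together with a map $\varrho:Z\bM\to\bM Z$. Its value at $P$ is $\cyc{PZ}$, and $f\in\cT_1(P,Q)$ acts as
\begin{equation}\label{eq:action}
\cyc{PZ}\overset{f}{\to}\cyc{\bM Q\bM^\vee Z}\cong\cyc{Q\bM^\vee Z\bM}\overset{\varrho}{\to}\cyc{Q\bM^\vee\bM Z}\overset{\ev}{\to}\cyc{QZ}.
\end{equation}
The standard two-term bimodule resolution of a tensor algebra gives a fibre sequence
\begin{equation}\label{seq:hom}
\cZ(R)(Z,Z')\to\RHom(Z,Z')\to\RHom(Z\bM,\bM Z').
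\end{equation}
Here $\RHom$ is taken over bimodules, and the second map is the commutator with the structure maps. In particular, a morphism in the derived category of bimodules which commutes with the structure maps lifts to $\cZ(R)$.

For $j\ge0$ put
\[
Z_j=(\bM^j,\id_{\bM^{j+1}})\in\cZ(\cR).
\]
By \eqref{eq:action}, the rotation $\cyc{\bM P\bM^j}\cong\cyc{P\bM^{j+1}}$ is an isomorphism of $\cT$-modules $Z_j\circ\Theta\cong Z_{j+1}$.

We would like to use the endomorphism $\coev:B\to\Psi B$, but $B$ need not be an object of $\cT$. We replace it by a strong shift equivalent one, in the sense of Williams \cite{Wms}. The complex $P_0=\bM^\vee\bM$ is an object of $\cT$. Let $x\in\cT_1(P_0,P_0)$ be the composite
\[
P_0\overset{\ev}{\longrightarrow}B\xrightarrow{\ \coev\otimes\coev\ }\bM\bM^\vee\bM\bM^\vee=\Psi P_0 .
\]
It defines a functor $\Z[x]\to\cT$. Let $\theta\in\pi_0T^m(\cT)$ be the image of $[x]$; it has weight $2^m$. Evaluation at $\Theta^N(P_0,x)$ gives functors $F_N:\cZ(R)\to\End^{\gr}(R)$, and by naturality
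\begin{equation}\label{eq:trF}
\tr\circ F_N=\tr_{\Theta^N\theta}.
\end{equation}

\begin{lem}\label{lem:sse}
We have $F_N(Z_j)\cong F_0(Z_{N+j})$. There are chain maps
\[
a:F_0(Z_N)\to\cyc{\bM^N},\qquad b:\cyc{\bM^N}\to F_0(Z_N),
\]
with $a$ induced by $\ev$, such that $ba=x$. If $N\ge1$, then $ab=g$. If $N=0$, then $ab$ sends the class of $c\in B$ to the Hattori--Stallings supertrace of left multiplication by $c$ on the right module $\bM$.
\end{lem}
\begin{proof}
The first assertion follows from $Z_j\circ\Theta\cong Z_{j+1}$. For $Z=Z_N$, formula \eqref{eq:action} makes sense for arbitrary complexes of bimodules $P$ and $Q$, and respects composition. Let $a$ and $b$ be the actions of $\ev$ and $\coev\otimes\coev$. Then $ba=x$, and $ab$ is the action of $\Psi(\ev)\circ(\coev\otimes\coev)=\coev$. Writing $\coev$ in terms of a dual basis of $\bM$ gives the stated descriptions of $ab$.
\end{proof}

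\section{Units of a dyadic field in \texorpdfstring{$TR$}{TR}}\label{sec:detect}

\begin{stan}\label{stan:dyadic}
The field $k$ is a finite extension of $\Q_2$, with ring of integers $\cO$. It contains $\mu_{2^\nu}$, where $\nu\ge2$, and $k(\mu_{2^{\nu+1}})/k$ is a ramified quadratic extension.
\end{stan}

If $k_0$ is any finite extension of $\Q_2$, then $k_0(\mu_{2^\nu})$ satisfies the assumption for large $\nu$. We keep it throughout this section.

\begin{lem}\label{lem:inj}
For $i\ge2$, the map $K_i(\cO;\Z/2^\nu)\to K_i(k;\Z/2^\nu)$ is bijective and the map $K_i(\End\cO;\Z/2^\nu)\to K_i(\End k;\Z/2^\nu)$ is injective.
\end{lem}
\begin{proof}
Finite fields of characteristic $2$ have no higher $K$-theory with $\Z/2^\nu$ coefficients. So the first assertion follows from the localization sequence. By the theorem of the heart \cite{Bar}, $K(\End\cO)$ is the $K$-theory of the abelian category of $\cO[x]$-modules that are finitely generated over $\cO$. By d\'evissage, the $K$-theory of the Serre subcategory of finite modules is a sum of $K$-theories of finite fields of characteristic $2$. The quotient category consists of the finite dimensional $k[x]$-modules on which $x$ is integral over $\cO$. It is a direct factor of the category of all finite dimensional $k[x]$-modules. Apply localization again.
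\end{proof}

Let $a\in k^\times=K_1(k)$ and $j\ge1$. By Lemma \ref{lem:inj} we may regard $v^ja$ as an element of $K_{qj+1}(\cO;\Z/2^\nu)$. Call $a$ \emph{negligible} if there is a $j$ such that, for every $m$, the cyclotomic trace sends $v^ja$ to zero in $\pi_{qj+1}(T^m(\cO);\Z/2^\nu)$. The negligible elements form a subgroup of $k^\times$.

\begin{prop}\label{prop:detect}
The element $-1$ is not negligible.
\end{prop}
\begin{proof}
The class $-1\in K_1(\cO)$ is the image of the Hopf element $\eta$. Suppose that it is negligible. The groups $\pi_i(THH(\cO);\Z/2^\nu)$ are finite. By the fundamental cofibre sequence, so are those of each $T^m(\cO)$. There is thus no $\lim^1$ term, and $v^j\eta=0$ in $\pi_*(TR(\cO);\Z/2^\nu)$. It follows that $\eta$ is divisible by $2^\nu$ in the ring $\pi_*L_{K(1)}TR(\cO)$. Hence
\begin{equation}\label{eq:eta}
\eta\cdot\pi_*L_{K(1)}X\subset2^\nu\pi_*L_{K(1)}X
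\end{equation}
for every spectrum $X$ which is $2$-adically equivalent to a $TR(\cO)$-module.

Consider
\[
X=\operatorname{holim}_n\Omega K(\cO[z]/z^n,(z)).
\]
By \cite[Theorem A]{McC}, which extends results of Hesselholt \cite{Hes} and of Betley and Schlichtkrull \cite{BS}, $X$ is equivalent to the limit of the spectra $THH(\cO)^{C_n}$ over all $n\ge1$, along the restriction maps. For odd $d$, the Frobenius and restriction maps identify $THH(\cO)^{C_{2^md}}$, after $2$-completion, with the product of copies of $T^m(\cO)$ indexed by the divisors of $d$ \cite[Section 4.2]{HM2}. Therefore $X$ is $2$-adically a product of copies of $TR(\cO)$, and satisfies \eqref{eq:eta}.

The extension of $k$ generated by a $2^\nu$-th root of $-1$ is ramified. By local class field theory, some unit has nontrivial $2^\nu$-th Hilbert symbol with $-1$. The residue field has a multiplicative group of odd order, so we may take this unit to be $1-c$ with $c$ in the maximal ideal. Thus $\eta\cdot(1-c)=\{-1,1-c\}$ is nonzero in $K_2(k;\Z/2^\nu)$. It stays nonzero after $K(1)$-localization. Indeed $k$ has cohomological dimension $2$, so by the Quillen--Lichtenbaum theorem \cite{RO} this group is not changed by localizing.

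The units $1-z$ lift to an element of $\pi_0X$. The substitution $z\mapsto c$ gives a map
\[
X\to\Omega\operatorname{holim}_nK(\cO/c^n),
\]
which sends that element to $1-c\in\pi_1\operatorname{holim}_nK(\cO/c^n)=\cO^\times$. The map $K(\cO)\to\operatorname{holim}_nK(\cO/c^n)$ is a $2$-adic equivalence, by the continuity theorem of Suslin and Panin (see \cite[Theorem F]{CMM}). So \eqref{eq:eta} implies that $\eta\cdot(1-c)$ is divisible by $2^\nu$ in $\pi_2L_{K(1)}K(\cO)$, and hence in $\pi_2L_{K(1)}K(k)$. This contradicts the previous paragraph.
\end{proof}

\section{The Cartan determinant}\label{sec:cartan}

Let $k$ satisfy the dyadic assumption \ref{stan:dyadic}, and let $\Lambda$, $M$ and $\partial$ be as in Section \ref{sec:torsion}. The graded bimodule $M$ has two bimodule differentials, $d_+=d$ and $d_-=\partial\cdot\id_\Lambda$. Write $M_\pm$ for the corresponding complexes. On $\cyc{M^N}$ they induce the two differentials compared in \eqref{eq:wN}.

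Choose an $\cO^n$-bimodule lattice in $\rad\Lambda$, and scale it so that it is closed under multiplication. Adding $\cO^n$ we obtain an order $\Lambda_\cO\subset\Lambda$. Choose an $\cO^n$-bimodule lattice $V_\cO\subset V$, scaling it degree by degree so that $d$ preserves $M_\cO=\Lambda_\cO\cdot V_\cO\cdot\Lambda_\cO$. Then $d_-$ preserves $M_\cO$ too. We make no claim about the torsion in the homology of $M_\cO$. Put
\[
\cR=\cO[t_+,t_-]/(t_+t_-),\qquad \cR^\circ=\cO[t_+^{\pm1}]\times\cO[t_-^{\pm1}],
\]
with $t_\pm$ of internal degree $1$.

A \emph{binary complex} is a graded module $X$ with two differentials $d_\pm$. It gives rise to a complex of graded $\cR$-modules
\[
(\cR\otimes_\cO X,\ t_+d_++t_-d_-),
\]
in which $X_i$ has internal degree $i$. This construction commutes with tensor products and duals. Graded $\cR^\circ$-modules are pairs of $\cO$-modules, and base change to $\cR^\circ$ recovers the pair of complexes $(X,d_\pm)$. We apply Section \ref{sec:period} to $B=\cR\otimes_\cO\Lambda_\cO$ and the complex $\bM$ associated with $M_\cO$.

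For a functor $H$ from graded rings to spectra, put $H^{\rel}=\fib(H(\cR)\to H(\cR^\circ))$. Suppose that $H$ preserves finite products and inverts the map $\cO[t]\to\cR$, $t\mapsto t_++t_-$. We then have a natural map
\begin{multline*}
\tau:H^{\rel}\simeq\fib\big(H(\cO[t])\to H(\cR^\circ)\big)\\
\longrightarrow\fib\big(H(\cO[t^{\pm1}])\to H(\cO[t^{\pm1}])^2\big)\simeq\Omega H(\cO[t^{\pm1}]).
\end{multline*}
This applies to $H=T^m$, whose value on both $\cO[t]$ and $\cR$ is $T^m(\cO)$. It also applies to $H=K(\End^{\gr}-)$. Indeed, a perfect graded complex over either ring has a functorial finite filtration by the degree of its generators, so by additivity both values are $\bigoplus_\Z K(\End\cO)$. Setting $t=1$ we obtain maps
\[
\tau:K(\End^{\gr})^{\rel}\to\Omega K(\End\cO),\qquad \tau:(T^m)^{\rel}\to\Omega T^m(\cO),
\]
which commute with $\tr$. The first is also defined with $k$ in place of $\cO$.

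By d\'evissage, $K_1(\End k)$ is the group of Galois equivariant functions $\bar k\to\bar k^\times$ which are $1$ almost everywhere. The value at $\lambda$ is obtained by passing to generalized $\lambda$-eigenspaces. We regard $w_N$ as such a function, equal to $1$ outside $\mu_N$, and we put $w_0=1$.

\begin{prop}\label{prop:xi}
There is a class $\xi\in\pi_0K(\cZ[1/2])^{\rel}$ such that, for every $N\ge0$, the element $\tau F_N(\xi)\in K_1(\End k)$ agrees with $w_{N+1}/w_N$ at all $\lambda\ne0$.
\end{prop}
\begin{proof}
Write $\cZ(\cR^\circ)=\cZ_+\times\cZ_-$. The ring $\Lambda_\cO^e$ is noetherian, and the complexes occurring in \eqref{seq:hom} have bounded, finitely generated homology. It follows that $\cZ_\pm[1/2]$ is a full subcategory of the corresponding category defined over $k$ from $\Lambda$ and $M_\pm$. We compare $Z_0$ with $Z_1$ in each factor.

In $\cZ_+[1/2]$ the two objects are isomorphic. Indeed, $\varepsilon\otimes1$ and $1\otimes\varepsilon$ are homotopic as maps $M_+^2\to M_+$, since both lift the identity of $\Lambda$. So by \eqref{seq:hom}, $\varepsilon$ lifts to an isomorphism
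\begin{equation}\label{map:plus}
Z_1\overset{\sim}{\longrightarrow}Z_0 .
\end{equation}

For the other factor, regard $\pi$ as an idempotent endomorphism of the algebra $\Lambda$. The complex $M_-$ is quasi-isomorphic to ${}_\pi\Lambda$, which is $\Lambda$ with its left action twisted by $\pi$. By adjunction, a structure map $\varrho$ on a bimodule $Z$ concentrated in degree zero is then the same as a linear map $\sigma:Z\to Z$ satisfying $\sigma(azb)=\pi(a)\sigma(z)\pi(b)$. In these terms $Z_0=(\Lambda,\pi)$ and $Z_1=({}_\pi\Lambda,\pi)$. By \eqref{seq:hom}, $\pi$ gives morphisms
\begin{equation}\label{map:minus}
Z_1\longrightarrow(S,\id)\longleftarrow Z_0 .
\end{equation}
Their fibres are ${}_\pi(\rad\Lambda)$ and $\rad\Lambda$, each with zero structure map. These have lattices, so the two fibre sequences lie in $\cZ_-[1/2]$.

The functor which forgets $\varrho$ has the section $Z\mapsto(Z,0)$. Hence $K(\cZ(R)[1/2])$ splits, naturally in $R$, as the sum of the image of this section and a complement $\bar K(R)$. By additivity, \eqref{map:plus} and \eqref{map:minus} give a nullhomotopy of the image of $[Z_1]-[Z_0]$ in $\bar K(\cR^\circ)$. This defines a class $\xi\in\pi_0\bar K^{\rel}\subset\pi_0K(\cZ[1/2])^{\rel}$.

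Fix $\lambda\in\bar k^\times$ and let $F_N^\lambda$ be $F_N$ followed by passage to the generalized $\lambda$-eigenspace. This is an exact functor, and it kills the objects with $\varrho=0$. So it turns \eqref{map:plus} and \eqref{map:minus} into quasi-isomorphisms $\phi_\pm$ between the two specializations of $F_N^\lambda(Z_1)$ and those of $F_N^\lambda(Z_0)$. The class $F_N^\lambda(\xi)$ is represented by these two objects together with $\phi_\pm$.

By Lemma \ref{lem:sse}, the map $a$ identifies $F_N^\lambda(Z_j)$ with the complex associated to the binary complex $\cyc{M^{N+j}}_\lambda$. This includes the case $N+j=0$. There $\cyc\Lambda=S$ is concentrated in degree zero, and $ab=\id$ because $\dim(\Lambda\cdot V)=I$; the torsion of this binary complex is $w_0=1$.

For $\lambda\ne1$ all these complexes are acyclic. For $\lambda=1$, the maps $\phi_\pm$ respect the markings. To see this, note that each object $Z$ in \eqref{map:plus} and \eqref{map:minus} has a bimodule map to $S$, and that the arrows commute with these maps. Together with $\pi\varepsilon$ and $\pi\circ\ev$, they induce compatible maps $F_N(Z)=\cyc{M_\pm^NP_0Z}\to S$. For $Z=Z_0$ and $Z=Z_1$ these restrict to the markings.

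It remains to identify $\tau$. It compares $\phi_+$ with $\phi_-$ by means of a homotopy between the two specialization maps on $K$-theory, and this homotopy is the identity on complexes extended from $\bar k[t]$. On determinant lines, the homotopy is an isomorphism compatible with exact sequences. A binary complex $X$ is filtered by its homogeneous components, each of which is extended from $\bar k[t]$. So the isomorphism $\det(X,d_+)\cong\det(X,d_-)$ is the identity of $\det X$. Therefore $\tau F_N^\lambda(\xi)$ is $w_{N+1}(\lambda)/w_N(\lambda)$ or its inverse, according to the orientation chosen for the loop coordinate. In the second case replace $\xi$ by $-\xi$.
\end{proof}

\begin{thm}\label{thm:neglig}
The element $u(\Lambda)$ is negligible.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:bcm} to $\cZ(\cR)$ and $\cZ(\cR^\circ)$. We obtain an integer $j\ge1$ and a class $\tilde\xi\in\pi_{qj}(K(\cZ)^{\rel};\Z/2^\nu)$ which maps to $v^j\xi$. For $N$ a power of $2$, put
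\[
\beta_N=\sum_{i=0}^{N-1}\big(\tau F_i(\tilde\xi)-\tau F_{N+i}(\tilde\xi)\big)\in K_{qj+1}(\End\cO;\Z/2^\nu).
\]
By Proposition \ref{prop:xi}, the corresponding sum for $\xi$ agrees with $w_N^2/w_{2N}$ away from $0$. By Theorem \ref{thm:u}, it therefore equals $\iota_1(u(\Lambda))+\iota_0(c)$ for some $c\in k^\times$. By Lemma \ref{lem:inj},
\[
\beta_N=\iota_1(v^ju(\Lambda))+\iota_0(v^jc).
\]
Hence, for all $m$ and $N$, $\tr\beta_N$ is the cyclotomic trace of $v^ju(\Lambda)$.

Now fix $m$. By Theorem \ref{thm:period} we can choose $N$ so that $\theta-\Theta^N\theta=2^\nu\theta'$ for some $\theta'\in\pi_0T^m(\cT)$. Then, by \eqref{eq:trF},
\[
\tr\beta_N=2^\nu\sum_{i=0}^{N-1}\tau\tr_{\Theta^i\theta'}(\tilde\xi)=0 .
\]
Since $j$ was chosen independently of $m$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:cartan}]
Passing to a Morita equivalent algebra and adding three factors equal to the ground field, we may assume that $\Lambda=S\oplus\rad\Lambda$ with $n\ge3$. Choose bases of the spaces $e_i(\rad\Lambda)e_j$, a model $\varepsilon:M\to\Lambda$, and a linear contraction of the cone of $\varepsilon$. These data and the multiplication of $\Lambda$ are defined over a finitely generated $\Q$-algebra. Reduce modulo a maximal ideal of that algebra. We obtain an algebra of the same form over a number field, with the same Cartan matrix. It has a model, and thus finite global dimension. Extending scalars, we may suppose that $k$ satisfies the dyadic assumption \ref{stan:dyadic}.

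By Theorem \ref{thm:neglig}, $u(\Lambda)$ and $u(\Lambda^{\op})$ are negligible. By Theorem \ref{thm:u}, so is $\det C_\Lambda$. As $\dim\Lambda\dim V=I$, we have $\det C_\Lambda=\pm1$. Proposition \ref{prop:detect} excludes the value $-1$.
\end{proof}

\section{From Leavitt path algebras to finite dimensional algebras}\label{sec:morita}

In this section $k$ is an algebraically closed field, $E$ and $F$ are finite purely infinite simple graphs, and we are given a $k$-algebra isomorphism $L(E)\cong L(F)$. We identify the two algebras and call them $L$. Let $R,R'\subset L$ be the path algebras of $E$ and $F$, and $J,J'$ their edge ideals.

For linear maps with values in $L$, write $\equiv$ for equality modulo maps of finite rank. For every $b\in L$ the space $(bR+R)/R$ is finite dimensional, as one checks on generators; the same holds for $R'$. Fix a linear projection $p:L\to R'$, and let $\tilde b:R'\to R'$ be the map $a\mapsto p(ba)$. Then $\tilde b\equiv b|_{R'}$, so $b\mapsto\tilde b$ is multiplicative modulo finite rank. This is the representation on the space of paths that underlies Poincar\'e duality in \cite{C}.

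\begin{lem}\label{lem:fock}
There is an injective linear map $\phi:R'\to R$ such that $b\phi\equiv\phi\tilde b$ for all $b\in L$.
\end{lem}
\begin{proof}
For $w\in F^0$ put $H_w=R\cap wL$. It has finite codimension in $wR$. Since $L$ is simple, we can write $1=\sum a_iwb_i$, and then $R\subset\sum a_iwb_iR$. It follows that $H_w$ is infinite dimensional. Put
\[
U_w=\bigoplus_{s(f)=w}fH_{r(f)}\subset wL .
\]
The map $(a_f)\mapsto\sum fa_f$ is a bijection $\bigoplus_{s(f)=w}r(f)L\to wL$, with inverse $a\mapsto(f^*a)$. Hence $U_w\cap H_w$ has finite codimension in both $H_w$ and $U_w$. Let $i_w$ be the first codimension minus the second.

If we replace each $H_w$ by a subspace of codimension $d_w$, the vector $(i_w)$ increases by $A_Fd-d$. For large $m$ every vertex emits at least two paths of length $m$. So for $d=\sum_{l<m}A_F^l(1,\dots,1)^t$, all entries of $A_Fd-d$ are positive. Using a multiple of this $d$, we may assume that $i_w>0$ for all $w$. There is then an injective linear map $\kappa_w:U_w\to H_w$ which is the identity on $U_w\cap H_w$ and is not onto.

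Define $\phi$ on paths by choosing $\phi(w)\in H_w\setminus\kappa_w(U_w)$ and putting $\phi(f\alpha)=\kappa_{s(f)}(f\phi(\alpha))$. Induction on length shows that $\phi$ is injective. The elements $b$ with $b\phi\equiv\phi\tilde b$ form a subalgebra, which by construction contains $F^0$ and $F^1$. It also contains each $f^*$, because
\[
f^*\phi\equiv f^*\phi\sum_{h\in F^1}\tilde h\,\widetilde{h^*}\equiv\sum_{h\in F^1}f^*h\,\phi\,\widetilde{h^*}=r(f)\phi\widetilde{f^*}\equiv\phi\widetilde{f^*}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:context}
For large $m$, the $(R',R)$-bimodule $X=R'J^m$ and the $(R,R')$-bimodule $Y=RJ'^m$ are finitely generated and projective on both sides. Moreover $X\subset R$ and $Y\subset R'$, and multiplication identifies $Y\otimes_{R'}X$ and $X\otimes_RY$ with open two-sided ideals $YX\subset R$ and $XY\subset R'$.
\end{prop}
\begin{proof}
For $a\in R'$, let $\deg a$ be the greatest length of a path of $E$ occurring in $\phi(a)$. The elements of degree at most $c$ form a finite dimensional space. Let $e\in E^1$. Modulo finite rank, $e^*$ acts on $R$ by deleting an initial edge $e$. So by Lemma \ref{lem:fock} there is a $c$ such that $\deg\widetilde{e^*}(a)<\deg a$ whenever $\deg a>c$.

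The elements $a-\sum_{e\in E^1}e\,\widetilde{e^*}(a)$, for $a\in R'$, lie in a finite dimensional subspace $W$ of $RR'$. Enlarge $W$ so that it contains the elements of $R'$ of degree at most $c$. By induction on degree, $R'\subset RW$. Thus $RR'=RW$ is a finitely generated left $R$-module. In particular $R'J^m\subset R$ for large $m$. The same holds with $E$ and $F$ exchanged.

So $X$ is an open right ideal of $R$. It is the sum of the left $R'$-modules $R'R\alpha$ with $|\alpha|=m$, and hence is finitely generated over $R'$. By Lemma \ref{lem:path}, $X$ is finitely generated projective on both sides, and $X\otimes_RY\to L$ is injective. Its image $XY\subset RY=Y\subset R'$ is a two-sided ideal, and it is open because $XYL=L$. The remaining assertions are symmetric.
\end{proof}

The quotients $R/YX$ and $R'/XY$ need not have finite global dimension. We remedy this by enlarging the Morita context, in the spirit of the categorical resolutions of \cite{KL}. We use a theorem of Iyama \cite{Iya}; see also \cite{Rin}. It says that if $G_0$ is a finite dimensional module over a finite dimensional algebra and $G_{i+1}=(\rad\End G_i)G_i\subset G_i$, then $\End(\bigoplus_iG_i)$ has finite global dimension.

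Call an idempotent $p$ of a ring $\Gamma$ \emph{good} if $\Gamma p$ and $p\Gamma$ are finitely generated projective over $p\Gamma p$ and multiplication $\Gamma p\otimes_{p\Gamma p}p\Gamma\to\Gamma$ is injective. In that case the idempotent ideal $\Gamma p\Gamma$ is a finitely generated projective right module. So $\Gamma\to\Gamma/\Gamma p\Gamma$ is a homological epimorphism: the $\Ext$ groups between modules over the quotient may be computed over $\Gamma$.

\begin{prop}\label{prop:gamma}
There is an algebra $\Gamma$ with orthogonal good idempotents $p$ and $p'$ such that:
\begin{itemize}
\item[i)] the Morita context $(p\Gamma p,\ p'\Gamma p',\ p'\Gamma p,\ p\Gamma p')$ is $(R,R',X,Y)$;
\item[ii)] $\Lambda=\Gamma/\Gamma p\Gamma$ and $\Lambda'=\Gamma/\Gamma p'\Gamma$ are finite dimensional, and $\Lambda$ has finite global dimension.
\end{itemize}
\end{prop}
\begin{proof}
Put $\Lambda_0=R'/XY$. Since $XL=L$, multiplication embeds $Y$ in $X^\vee=\Hom_R(X,R)$. The quotient $Q=X^\vee/Y$ is an $(R,\Lambda_0)$-bimodule, finitely presented over $R$. It is faithful over $\Lambda_0$. Indeed, let $(x_i,\varphi_i)$ be a dual basis of $X$. If $a\in R'$ satisfies $\varphi_ia=y_i\in Y$ for all $i$, then $a=\sum x_iy_i\in XY$. So the right module $\Lambda_0$ embeds in a finite power of $Q$.

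By Iyama's theorem there is a submodule $G=\Lambda_0\oplus G'$ of a finitely generated free right $\Lambda_0$-module such that $\Lambda=\End G$ has finite global dimension. Put
\[
\tilde Q=\Hom_{\Lambda_0}(G,Q)=Q\oplus\Hom_{\Lambda_0}(G',Q).
\]
This is an $(R,\Lambda)$-bimodule. It is faithful over $\Lambda$, since $G$ embeds in a power of $Q$. It is the kernel of a map between finite powers of $Q$, so it is finitely presented over the hereditary ring $R$. Choose a resolution by finitely generated projective left $R$-modules
\[
0\to\tilde Y\to\tilde P\to\tilde Q\to0
\]
which is the direct sum of $\id:R\to R$, of $Y\subset X^\vee$, and of a resolution of $\Hom_{\Lambda_0}(G',Q)$.

Put $\tilde X=\Hom_R(\tilde P,R)$. The endomorphisms of $\tilde P$, written on the right, form the ring $\tilde X\otimes_R\tilde P$. Let $\Gamma$ be the subring of those which preserve $\tilde Y$ and act on $\tilde Q$ as an element of $\Lambda$. We have an exact sequence
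\begin{equation}\label{seq:gamma}
0\to\tilde X\otimes_R\tilde Y\to\Gamma\to\Lambda\to0 .
\end{equation}

Let $p$ and $p'$ be the projections onto the summands $R$ and $X^\vee$. Then $p\Gamma p=R$, $\Gamma p=\tilde X$ and $p\Gamma=\tilde Y$. So $p$ is good and $\Gamma/\Gamma p\Gamma=\Lambda$. By \eqref{seq:gamma}, $p'\Gamma p'$ is an extension of $\Lambda_0$ by $X\otimes_RY=XY$. The action of $R'$ on $X^\vee$ thus gives an isomorphism $R'\cong p'\Gamma p'$, and i) follows. The image of $\Gamma p\Gamma$ in $\Lambda'$ is a quotient of $\tilde X\otimes_R(R/YX)\otimes_R\tilde Y$, which is finite dimensional. This proves ii).

It remains to show that $p'$ is good. By \eqref{seq:gamma}, $p'\Gamma$ and $\Gamma p'$ contain $X\otimes_R\tilde Y$ and $\tilde X\otimes_RY$ with finite codimension. So both are finitely generated over $R'$. The first is a submodule of the projective module $X\otimes_R\tilde P$, and hence is projective. For the second, we have $\Gamma p'/(\tilde X\otimes_RY)=G$. Lift the components of an embedding $G\subset\Lambda_0^c$ to elements of $p'\Gamma$. Left multiplication by them gives a map $\Gamma p'\to R'^c$ whose kernel lies in the projective module $\tilde X\otimes_RY$. Its kernel and image are both projective, and so $\Gamma p'$ is projective.

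The kernel of $\Gamma p'\otimes_{R'}p'\Gamma\to\Gamma$ is a submodule of a projective right $\Gamma$-module, and is annihilated by $p'$. It therefore suffices to show that $\gamma\Gamma p'=0$ implies $\gamma=0$, for $\gamma\in\Gamma$. If $\gamma\Gamma p'=0$, the submodule $\gamma\tilde X$ of the projective module $\tilde X$ is annihilated by $YX$. Since $YXL=L$, we get $\gamma\tilde X=0$, and thus $\gamma=0$.
\end{proof}

\begin{thm}\label{thm:reduce}
The algebra $\Lambda'$ has finite global dimension, and
\[
\det(I-A_E)/\det C_\Lambda=\det(I-A_F)/\det C_{\Lambda'} .
\]
\end{thm}
\begin{proof}
Let $\cN$ be the category of finite dimensional right $\Gamma$-modules $T$ such that $Tp$ is annihilated by a power of $J$. We claim that the same category is obtained from $p'$ and $J'$. Suppose that $TpJ^a=0$. The module $Tp'/Tp'XY$ is annihilated by the open ideal $XY$. The submodule $Tp'XY$ lies in $TpY$. The right ideal $J^aY$ of $R'$ is open, because $J^aYL=L$. So for some $c$ we have $YJ'^c\subset J'^c\subset J^aY$, and $TpYJ'^c=0$. The claim follows by symmetry.

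Let $S_v$ be the simple right $R$-module at $v\in E^0$, and put $T_v=S_v\otimes_Rp\Gamma\in\cN$. The module $S_v$ has the resolution
\[
0\to\bigoplus_{s(e)=v}r(e)R\to vR\to S_v\to0 .
\]
As $p$ is good, $T_v$ is perfect over $\Gamma$, and
\begin{equation}\label{eq:adj}
\Ext_\Gamma^*(T_v,T)=\Ext_R^*(S_v,Tp).
\end{equation}
The finite dimensional $\Lambda$-modules are also perfect over $\Gamma$, since $\Lambda$ is perfect over $\Gamma$ and has finite global dimension.

A simple object $T$ of $\cN$ is either a $\Lambda$-module, or satisfies $Tp\cong S_v$ for a unique $v$. In the second case it is the unique simple quotient of $T_v$, and the kernel of $T_v\to T$ is a $\Lambda$-module. Hence every object of $\cN$ is perfect, and the $T_v$ together with the simple $\Lambda$-modules form a basis of $K_0(\cN)$. The finite dimensional $\Lambda'$-modules belong to $\cN$, and $p'$ is good. So $\Lambda'$ has finite global dimension.

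Consider the Euler form $\chi=\sum_i(-1)^i\dim_k\Ext^i_\Gamma$ on $K_0(\cN)$. By \eqref{eq:adj}, its matrix in the basis above is block triangular. The block of the $T_v$ is $I-A_E$. The other block is the Euler matrix of the simple $\Lambda$-modules, which up to transposition is $C_\Lambda^{-1}$. So $\det\chi=\det(I-A_E)/\det C_\Lambda$. The same argument applies to $p'$, and $\det\chi$ does not depend on the choice of a $\Z$-basis.
\end{proof}

\section{Classification theorems}\label{sec:class}

\begin{thm}\label{thm:det}
Let $k$ be a field of characteristic zero and let $E$ and $F$ be finite, purely infinite simple graphs. If the rings $L(E)$ and $L(F)$ are Morita equivalent, then $\det(I-A_E)=\det(I-A_F)$.
\end{thm}
\begin{proof}
We have $L(E)\cong\End P$ for some nonzero finitely generated projective right $L(F)$-module $P$. Since $L(F)$ is purely infinite simple, $L(F)$ is a direct summand of $P$ \cite{AGP}. By \cite{AMP}, the complement is a finite sum of modules $w_iL(F)$ with $w_i\in F^0$. Form a graph $F'$ by adding to $F$, for each $i$, a new source with a single edge ending at $w_i$. Then $L(F)$ is a full corner of $L(F')$, and the $i$-th new vertex is equivalent to $w_i$. So $L(F')\cong\End P$. Moreover $F'$ is purely infinite simple and $\det(I-A_{F'})=\det(I-A_F)$. We may therefore assume that the rings $L(E)$ and $L(F)$ are isomorphic.

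Both rings have center $k$ \cite{AC}. Composing the isomorphism with an automorphism of $L(F)$ which acts only on the coefficients, we make it $k$-linear. Now extend scalars to $\bar k$ and apply Theorem \ref{thm:reduce}. By Theorem \ref{intro:cartan}, $\det C_\Lambda=\det C_{\Lambda'}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:class}]
The conditions are necessary by Theorem \ref{thm:det} and the identification $(K_0(L(E)),[1])=(\BF(E),[1]_E)$. They are sufficient by \cite[Theorem 1.25 and Corollary 2.7]{ALPS}.
\end{proof}

\begin{coro}\label{coro:splice}
In characteristic zero, a Cuntz splice always changes the Morita equivalence class of the Leavitt path algebra of a finite purely infinite simple graph. In particular, $L_2$ and $L_{2^-}$ are not Morita equivalent.
\end{coro}
\begin{proof}
This is to be read for graphs with finite Bowen--Franks group, that is, with $\det(I-A_E)\ne0$; when the determinant is zero, Theorem \ref{intro:class} shows instead that the class is preserved. The Cuntz splice preserves $\BF(E)$ and changes the sign of the determinant \cite{ALPS}. Apply Theorem \ref{thm:det}.
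\end{proof}

\begin{coro}\label{coro:dyn}
Let $k$, $E$ and $F$ be as in Theorem \ref{intro:class}, and assume that the graphs have no sources. Then $L(E)$ and $L(F)$ are Morita equivalent if and only if the two-sided edge shifts are flow equivalent. They are isomorphic if and only if the one-sided edge shifts are continuously orbit equivalent.
\end{coro}
\begin{proof}
The invariants in the two parts of Theorem \ref{intro:class} are complete for these two relations, by the theorems of Franks \cite{Fra} and of Matsumoto and Matui \cite{MM}.
\end{proof}

\begin{rem}
Over $\C$, the algebras $L_2$ and $L_{2^-}$ have isomorphic $C^*$-completions \cite{Ror} and are polynomially homotopy equivalent \cite{CM}. By Theorem \ref{thm:det}, neither relation implies Morita equivalence of Leavitt path algebras. By base change, Theorem \ref{thm:det} also holds for $\ell$-linear Morita equivalences over any commutative ring $\ell$ with $\ell\otimes\Q\ne0$. So over such ground rings, the homotopy equivalences of \cite{C} cannot in general be replaced by isomorphisms.
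\end{rem}

\end{document}
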